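\documentclass[10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bfG}{{\mathbf G}}
\newcommand{\bfH}{{\mathbf H}}
\newcommand{\bfN}{{\mathbf N}}
\newcommand{\tH}{\tilde{\mathbf H}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\SL}{\operatorname{\mathbf{SL}}}
\newcommand{\PGL}{\operatorname{\mathbf{PGL}}}
\newcommand{\GL}{\operatorname{\mathbf{GL}}}
\newcommand{\fin}{{\mathrm{fin}}}

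\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Adelic arithmeticity of linear lattices in products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Zariski dense representation of a lattice in a product of locally compact groups into a simple algebraic group has locally finite image, or comes from a discrete quotient of one factor, or is arithmetic in an adelic sense. The field is arbitrary, the representation need not be faithful, and no finiteness condition is imposed on the lattice or on the factors. It follows that every linear lattice in a product is arithmetic, up to its amenable radical and discrete quotients of the factors.
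\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

\subsection{Motivation}
Let $\Gamma$ be a lattice in a product $G=G_1\times\dots\times G_n$ of locally compact groups. We say that $\Gamma$ has \emph{dense projections} if its image in each $G_i$ is dense. This can always be arranged by replacing $G_i$ with the closure of that image. The aim of this paper is to show that the linear representations of such a lattice come from arithmetic, apart from two kinds of exceptions that cannot be avoided.

Two theorems of this type are known. Bader, Furman and Sauer~\cite{BFS} allow $\Gamma$ to be infinitely generated. They assume that $G$ is the product of a semi-simple real Lie group, into which $\Gamma$ injects, and a totally disconnected group. Caprace and Monod~\cite{CM} allow arbitrary factors. They assume that $\Gamma$ is finitely generated and has a faithful Zariski dense representation in a semi-simple group in characteristic different from $2$ and $3$. We remove the hypotheses of both theorems at once.

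The basic infinitely generated examples are the groups of rational points over a global field $K$, such as
\[
	\PGL_2(K)<\PGL_2(K_{\nu_0})\times{\prod_{\nu\ne\nu_0}}'\PGL_2(K_\nu).
\]
When the factors are arbitrary, nothing seems to confine the field of definition. One may ask whether groups like $\PGL_2(\bar\bbQ)$, $\PGL_2(\bbQ(t))$ or $\PGL_3(\bar\bbF_p[t,t^{-1}])$ are, in a non-trivial way, lattices in products of some exotic locally compact groups. The main step of our proof shows that they are not: the field of traces is always a global field.

\subsection{Notation and basic setup}
By a \emph{simple group} over a field we mean a connected, adjoint, absolutely simple linear algebraic group. Our notation for arithmetic groups is adapted from~\cite{BFS}. Let $K$ be a global field and $\calV$ its set of places. For $S\subset\calV$ we write $S^\infty$ and $S^\fin$ for the archimedean and the non-archimedean places in $S$, and we put
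\[
	\calO[S]=\{x\in K\mid x\in\calO_\nu\text{ for all }\nu\in\calV^\fin-S\}.
\]
Let $\bfH$ be a simple $K$-group, with a fixed embedding into some $\GL_N$, and let $\iota\colon\tH\to\bfH$ be its simply connected cover. We denote by $\bfH_S$ the restricted product of the groups $\bfH(K_\nu)$, $\nu\in S$, with respect to the subgroups $\bfH(\calO_\nu)$. The map $\iota\colon\tH_S\to\bfH_S$ is proper. Its image $\bfH_S^+$ is a closed normal subgroup with abelian quotient. We set
\[
	\bfH(\calO[S])^+=\bfH(\calO[S])\cap\bfH_S^+ .
\]

\begin{definition}
The triple $(K,\bfH,S)$ is a \emph{simple arithmetic datum} if $\bfH$ is isotropic at every place of $S$, anisotropic at every archimedean place outside $S$, and $S$ has at least two elements. The set $S$ may be infinite.

An \emph{arithmetic datum} is a finite, possibly empty, family of simple arithmetic data $(K_a,\bfH_a,T_a)$. We denote it again by $(K,\bfH,S)$, where $S$ is the disjoint union of the $T_a$. The symbols $\bfH(K)$, $\bfH_S$, $\bfH(\calO[S])$ and so on then stand for the products over $a$.
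\end{definition}

\subsection{Arithmetically constructed lattices}
The following is a version of \cite[Definition~1.3]{BFS} that covers all global fields and depends only on the commensurability class.

\begin{definition}
Let $(K,\bfH,S)$ be an arithmetic datum. A subgroup of $\bfH(K)$ is \emph{arithmetically constructed} if it is commensurable with a group lying between $\bfH(\calO[S])^+$ and $\bfH(\calO[S])$.
\end{definition}

For finite $S$ this just means being commensurable with $\bfH(\calO[S])$, see \cite[I.3.2.9]{Margulis}. For $\bfH=\PGL_2$ and $S=\calV$, every group between the image of $\SL_2(K)$ and $\PGL_2(K)$ is an example. The next proposition, proved in Section~\ref{sec:lattices}, says that these groups are lattices in products.

\begin{prop}\label{prop:converse}
Let $(K,\bfH,S)$ be a simple arithmetic datum, let $\Sigma<\bfH(K)$ be arithmetically constructed, and let $\nu\in S$. Then $\Sigma$ is a lattice in the product of its closures in $\bfH(K_\nu)$ and in $\bfH_{S-\{\nu\}}$. These closures contain $\bfH(K_\nu)^+$ and $\bfH_{S-\{\nu\}}^+$.
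\end{prop}

\subsection{Main result}
Our main theorem is a converse.

\begin{theorem}\label{thm:main}
Let $\Gamma<G=G_1\times\dots\times G_n$ be a lattice with dense projections in a product of locally compact groups. Let $\bfG$ be a simple group over an algebraically closed field $F$, and let $\rho\colon\Gamma\to\bfG(F)$ be a homomorphism with Zariski dense image. Then one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The group $\rho(\Gamma)$ is locally finite.
\item For some $i$ we have $\rho=\bar\rho\circ\pr_i$, where $\bar\rho\colon G_i\to\bfG(F)$ is a homomorphism with open kernel.
\item There are a simple arithmetic datum $(K,\bfH,S)$ with $K\subset F$, an isogeny $\varphi\colon\bfH_F\to\bfG$, and a homomorphism $\sigma\colon\Gamma\to\bfH(K)$ with $\rho=\varphi\circ\sigma$, such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\sigma(\Gamma)$ is arithmetically constructed;
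\item there is a partition $S=S_1\sqcup\dots\sqcup S_n$, with at least two non-empty parts, such that $\sigma$ extends to a product $\bar\sigma\colon G\to\bfH_S$ of continuous homomorphisms $\bar\sigma_i\colon G_i\to\bfH_{S_i}$;
\item each $\bar\sigma_i$ is an open map onto a closed subgroup $Q_i$ with $\bfH_{S_i}^+<Q_i<\bfH_{S_i}$;
\item $\Ker\rho$ is a lattice in $\Ker\bar\sigma$, and $\sigma(\Gamma)$ is a lattice in $\prod Q_i$.
\end{enumerate}
\end{enumerate}
\end{theorem}

In characteristic $0$ case (a) does not occur and $\varphi$ is an isomorphism. None of the three cases can be omitted. Every Zariski dense group occurs in (b), with $\Gamma=G$ discrete. Every arithmetically constructed group of a simple datum occurs in (c), by Proposition~\ref{prop:converse}. Example~\ref{ex:locfin} satisfies (a) and neither of the others.

We call a group \emph{linear} if it embeds into a finite product of general linear groups over arbitrary fields. Theorem~\ref{thm:main} describes all linear lattices in products, together with their ambient groups, modulo the amenable radical.

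\begin{theorem}\label{thm:linear}
Let $\Gamma<G_1\times\dots\times G_n$ be a linear lattice with dense projections in a product of locally compact groups. After replacing $\Gamma$ by a finite index subgroup, and each $G_i$ by the closure of the projection of that subgroup, the following holds. Let $R_i$ be the amenable radical of $G_i$ and $R=\prod R_i$.
\begin{enumerate}
\item $\Gamma\cap R$ is a lattice in $R$.
\item There are an arithmetic datum $(K,\bfH,S)$, a partition $S=S_1\sqcup\dots\sqcup S_n$ and discrete groups $\Theta_i$ such that $G_i/R_i$ is isomorphic to a closed subgroup of $\bfH_{S_i}\times\Theta_i$ containing $\bfH_{S_i}^+\times 1$.
\item Put $\Theta=\prod\Theta_i$. These isomorphisms carry $\Gamma/(\Gamma\cap R)$ to a subgroup of $\bfH(K)\times\Theta$ that is commensurable with a group between $\bfH(\calO[S])^+\times1$ and $\bfH(\calO[S])\times\Theta$.
\end{enumerate}
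\end{theorem}

If $\Gamma$ is finitely generated, then $S$ is finite, and $\Gamma/(\Gamma\cap R)$ is virtually the direct product of an $S$-arithmetic group and a subgroup of $\Theta$. In general the discrete part does not split off, see Example~\ref{ex:nosplit}.

The next corollary extends the main theorem of~\cite{BFS} to all local fields, to arbitrary locally compact groups $D$, and to lattices that do not inject into $H$.

\begin{corollary}\label{cor:HxD}
For $1\le a\le m$ let $\bfG_a$ be an isotropic simple group over a local field $k_a$, and let $H_a$ be a closed subgroup with $\bfG_a(k_a)^+<H_a<\bfG_a(k_a)$. Let $H=\prod H_a$, let $D$ be a locally compact group, and let $\Gamma<H\times D$ be a lattice whose projections to $D$ and to each $H_a$ are dense. Then there are an arithmetic datum $(K,\bfH,S)$ and a decomposition $S=\{\nu_1,\dots,\nu_m\}\sqcup S'$ such that:
\begin{enumerate}
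\item $H_a$ is isomorphic to a closed group between $\bfH(K_{\nu_a})^+$ and $\bfH(K_{\nu_a})$;
\item there is an exact sequence $1\to C\to D\to Q\to1$ of topological groups, where $Q$ is a closed group between $\bfH_{S'}^+$ and $\bfH_{S'}$, and $C$ contains $\Gamma\cap D$ as a cocompact lattice;
\item these maps identify $\Gamma/(\Gamma\cap D)$ with an arithmetically constructed subgroup of $\bfH(K)$.
\end{enumerate}
Moreover, $S$ is finite if and only if $Q$ is compactly generated, if and only if $\Gamma/(\Gamma\cap D)$ is finitely generated.
\end{corollary}

We also obtain an alternative between arithmeticity and non-linearity, of the kind introduced by Monod~\cite{Monod}, with no finiteness or integrability assumption.

\begin{corollary}\label{cor:simple}
Let $G_1,G_2$ be non-discrete, topologically simple, locally compact groups and let $\Gamma<G_1\times G_2$ be a lattice with dense projections. Then either every linear image of $\Gamma$ is amenable, or there is a simple arithmetic datum with $S=\{\nu_1,\nu_2\}$ and there are isomorphisms $G_i\cong\bfH(K_{\nu_i})^+$ under which $\Gamma$ is commensurable with $\bfH(\calO[S])$.
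\end{corollary}

\begin{remark}
The closest earlier results are \cite[Theorem~1.5]{BFS} and \cite[Theorem~5.1]{CM}, recalled above. The latter builds on~\cite{Monod}, and its authors note that the restriction on the characteristic can be weakened slightly. For algebraic ambient groups, arithmeticity is due to Margulis~\cite{Margulis} and Venkataramana~\cite{Venky}, with an adelic version by Oh~\cite{Oh}. Corollary~\ref{cor:HxD} overlaps with Hrushovski's classification of approximate lattices in semi-simple groups over local fields \cite[Theorem~7.4]{Hrushovski}, which applies to the projection to $H$ of $\Gamma\cap(H\times W)$ for a compact symmetric identity neighbourhood $W\subset D$.

Our proof rests on the super-rigidity theorem of Bader and Furman over complete valued fields~\cite{BF} and on two openness theorems of Pink~\cite{Pink1,Pink2}. Bader and Furman derive criteria for non-linearity from their theorem. They also point out, crediting Venkataramana, that it can replace finite generation in Margulis' arithmeticity theorems. The new ingredient here is a bound for the heights of traces in terms of commensuration indices (Proposition~\ref{prop:index}).

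We make no claim about the structure of the amenable radical. Nor do we treat discrete subgroups of infinite covolume, which are the subject of the Greenberg--Shalom question~\cite{BFMvL}.
\end{remark}

\subsection{Strategy of proof}
Assume that (a) and (b) fail, and put $\Sigma=\rho(\Gamma)$. The proof of Theorem~\ref{thm:main} has four parts.
\begin{enumerate}
\item A compact open subgroup of $G_i/G_i^0$ defines a commensurated subgroup $\Delta_i<\Sigma$. By super-rigidity, for each non-archimedean absolute value that makes $\Sigma$ unbounded, one of the $\Delta_i$ is bounded and Zariski dense.
\item By Pink's theorem on compact groups, each such place at which the trace of $g\in\Sigma$ has a pole contributes a factor to the finite index $[\Delta_i:\Delta_i\cap g^{-1}\Delta_i g]$. So the number of poles, counted with multiplicity, is bounded over all finitely generated subfields of the trace field. Together with a finiteness statement for archimedean places, this forces the trace field to be global.
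\item We pass to a minimal model $(K,\bfH)$ and let $S$ be the set of places at which $\Sigma$ is unbounded. The extensions given by super-rigidity assemble to a homomorphism $G\to\bfH_S$. Its image is closed by a volume argument, and it contains $\bfH_S^+$ by strong approximation.
\item The lattice $\Sigma$ then has finite index in any larger discrete subgroup of this image, which gives arithmeticity.
\end{enumerate}

\section{Generalities on lattices}\label{sec:lattices}

The first lemma is standard, see \cite[Lemma~1.6]{Raghunathan} for the first part.

\begin{lemma}\label{lem:basic}
Let $\Gamma$ be a lattice in a locally compact group $G$. If $L<G$ is closed and contains $\Gamma$, then $\Gamma$ is a lattice in $L$ and $L$ has finite covolume in $G$. If $U<G$ is open, then $\Gamma\cap U$ is a lattice in $U$.
\end{lemma}

\begin{lemma}\label{lem:proper}
Let $\Phi\colon G\to H$ be a continuous homomorphism of locally compact groups with kernel $N$. Let $\Gamma<G$ be a lattice such that $\Phi(\Gamma)$ is discrete. Then $\Gamma\cap N$ is a lattice in $N$, the map $\Phi$ is open onto a closed subgroup of $H$, and $\Phi(\Gamma)$ is a lattice in $\Phi(G)$.
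\end{lemma}

\begin{proof}
The group $\Gamma N=\Phi^{-1}(\Phi(\Gamma))$ is closed, and $N$ is open in it. By Lemma~\ref{lem:basic}, $\Gamma\cap N$ is a lattice in $N$ and $\Gamma N/N$ is a lattice in $G/N$. So we may assume that $\Phi$ is injective, and we have to show that it is proper.

Let $B\subset H$ be compact, let $W\subset G$ be a compact identity neighbourhood, and put $B'=B\Phi(W)$. Each coset $g\Gamma$ meets $\Phi^{-1}(B')$ in at most $|\Phi(\Gamma)\cap B'^{-1}B'|$ points. As $\Gamma$ has finite covolume, the compact subsets of $\Phi^{-1}(B')$ have bounded Haar measure. Hence there is a finite maximal family of disjoint translates $g_jW$ with $g_j\in\Phi^{-1}(B)$. The closed set $\Phi^{-1}(B)$ lies in the union of the sets $g_jWW^{-1}$, so it is compact.
\end{proof}

Let $\bfH$ be an isotropic simple group over a local field $k$. We use the following facts about $\bfH(k)^+=\iota(\tH(k))$, for which see \cite[I.1.5, I.2.3]{Margulis}. It is a closed, cocompact, normal subgroup of $\bfH(k)$ with trivial centralizer. It is Zariski dense, compactly generated, non-amenable, and simple as an abstract group. For archimedean $k$ it is the identity component. For non-archimedean $k$, every proper open subgroup of $\tH(k)$ is compact \cite[Theorem~T]{Prasad}. Note also that the groups $\tH(K_\nu)$, $\nu\in S$, generate a dense subgroup of $\tH_S$.

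\begin{lemma}\label{lem:normal}
With $\bfH$ and $k$ as above, let $X$ be any group, and let $M<\bfH(k)\times X$ be normalized by $\bfH(k)^+\times1$. If $M$ projects non-trivially to $\bfH(k)$, then $M$ contains $\bfH(k)^+\times 1$.
\end{lemma}

\begin{proof}
The commutators of $M$ with $\bfH(k)^+\times1$ lie in both groups and are not all trivial. So the intersection is a non-trivial normal subgroup of $\bfH(k)^+\times1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
By reduction theory \cite[I.3.2]{Margulis}, $\bfH(\calO[S])$ is a lattice in $\bfH_S$ and $\tH(\calO[S])$ is a lattice in $\tH_S$. So $\bfH(\calO[S])^+$ is a lattice in $\bfH_S^+$, and the image of $\bfH(\calO[S])$ in $\bfH_S/\bfH_S^+$ is discrete \cite[Theorem~1.13]{Raghunathan}. It follows that $L=\Sigma\bfH_S^+$ is closed and that $\Sigma$ is a lattice in $L$.

Since $\bfH(K_\nu)/\bfH(K_\nu)^+$ is compact, the projection $L_2$ of $L$ to $\bfH_{S-\{\nu\}}$ is closed. Let $L_1$ be the closure of the projection of $L$ to $\bfH(K_\nu)$. Then $L$ is normal and cocompact in $L_1\times L_2$, so $\Sigma$ is a lattice in $L_1\times L_2$. For $T\subsetneq S$, the group $\tH(\calO[S])$ is dense in $\tH_T$ by strong approximation \cite[II.6.8]{Margulis}. So is each of its finite index subgroups, as $\tH_T$ has no proper closed subgroup of finite index. Hence $\Sigma$ is dense in $L_1$ and in $L_2$.
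\end{proof}

\section{Traces and models of Zariski dense groups}\label{sec:models}

In this section $\bfG$ is a simple group over an algebraically closed field $F$ of characteristic $p\ge0$, and $\Sigma<\bfG(F)$ is a Zariski dense subgroup. The arguments are of a classical kind, going back to Borel~\cite{Borel} and Vinberg~\cite{Vinberg}, and the notion of a model is Pink's~\cite{Pink1}. We give proofs because $\Sigma$ need not be finitely generated.

Let $V$ be the irreducible representation of $\bfG$ whose highest weight is the highest root. Let $d$ be its dimension and $\tau$ its character. The non-zero weights of $V$ are roots, and for $p=0$ it is the adjoint representation. The \emph{trace field} $E_\Sigma\subset F$ is the field generated by $\tau(\Sigma)$.

The morphism $\bfG\to\SL(V)$ is injective on points, hence finite. By Burnside's theorem $\Sigma$ contains a basis $s_1,\dots,s_{d^2}$ of $\End(V)$. Every matrix coefficient of $V$ is a linear combination of the functions $x\mapsto\tau(s_jx)$. Therefore
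\begin{equation}\label{eq:integral}
	F[\bfG]\text{ is integral over }F[\tau(s_1\,\cdot\,),\dots,\tau(s_{d^2}\,\cdot\,)].
\end{equation}
In particular $\tau$ is not constant, so $\tau(\Sigma)$ is infinite.

\begin{lemma}\label{lem:dense}
\leavevmode
\begin{enumerate}
\item A non-trivial subgroup of $\bfG(F)$ normalized by $\Sigma$ is Zariski dense. So is an infinite commensurated subgroup of $\Sigma$.
\item If $\Sigma$ is not locally finite, it has a finitely generated Zariski dense subgroup.
\item Given an absolute value on $F$, the group $\Sigma$ is bounded if and only if $\tau(\Sigma)$ is bounded, if and only if all eigenvalues of its elements on $V$ have absolute value $1$.
\item If $\Sigma$ is unbounded, it normalizes no non-trivial bounded subgroup of $\bfG(F)$.
\item Let $\bfH$ be a simple group over a global field $K$. If a Zariski dense subgroup of $\bfH(K)$ is bounded at each place of a set $T$, then it is relatively compact in $\bfH_T$.
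\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Zariski closure in the first case, and its identity component in the second, is a non-trivial normal subgroup of $\bfG$.

(2) Take a finitely generated subgroup whose Zariski closure has maximal dimension. The identity component of this closure is non-trivial, and it does not change when finitely many generators are added. So it is normalized by $\Sigma$.

(3) A bounded group has eigenvalues of absolute value $1$, which implies bounded traces. Bounded traces imply boundedness by~\eqref{eq:integral}.

(4) Such a subgroup is Zariski dense by (1), so it contains a basis of $\End(V)$. Then the conjugation action of $\Sigma$ on $\End(V)$ is bounded, and all quotients of two eigenvalues of an element of $\Sigma$ have absolute value $1$. Since the determinant is $1$, part (3) shows that $\Sigma$ is bounded.

(5) Apply \eqref{eq:integral}, over $\bar K$, to the coordinates of $\bfH\subset\GL_N$ and the inverse of the determinant. The resulting monic equations involve finitely many constants from $\bar K$, and these are integral over $\calO_\nu$ for almost all $\nu$. For such $\nu\in T$ the traces are integral by (3), so the group lies in $\bfH(\calO_\nu)$.
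\end{proof}

We recall the structure of an isogeny $\varphi\colon\bfH\to\bfG$ of simple $F$-groups, see \cite[9.6]{Springer} and \cite[\S1]{Pink1}. It is bijective on points, and it is an isomorphism if $p=0$. If $p>0$, there is a bijection $\alpha\mapsto\alpha'$ from the roots of $\bfH$ to those of $\bfG$ with $\varphi^*\alpha'=q(\alpha)\alpha$, where $q(\alpha)$ is a power of $p$. The function $\alpha'\mapsto q(\alpha)$ determines the pair $(\bfH,\varphi)$ up to isomorphism. Either $q$ is constant, or $p\in\{2,3\}$ and $q$ takes a value $q_0$ on the long roots and $pq_0$ on the short roots. For $p=0$ we put $q=1$.

The representation $V\circ\varphi$ is irreducible with highest weight $q(\beta)\beta$, where $\beta$ is the highest root of $\bfH$ if $q$ is constant and the highest short root otherwise. Hence
\begin{equation}\label{eq:character}
	\tau\circ\varphi=\chi_\beta^{\,q(\beta)},
\end{equation}
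where $\chi_\beta$ is the character of the irreducible representation of $\bfH$ with highest weight $\beta$. If $\bfH$ is defined over a subfield, then so is $\chi_\beta$, because $\beta$ is fixed by all diagram automorphisms. If $\varphi$ has non-zero derivative, then $q=1$ on the long roots. In that case $q\le3$, and for given $\bfH$ there are at most two possibilities for the function $\tau\circ\varphi$.

\begin{definition}
A \emph{model} of $\Sigma$ over a subfield $E\subset F$ is a simple $E$-group $\bfH$ together with an isogeny $\varphi\colon\bfH_F\to\bfG$ such that $\Sigma\subset\varphi(\bfH(E))$.
\end{definition}

We will use the following elementary fact. A morphism over $F$ between affine $E$-varieties is defined over $E$ if it sends a Zariski dense set of $E$-points to $E$-points.

\begin{lemma}\label{lem:models}
\leavevmode
\begin{enumerate}
\item If $(\bfH,\varphi)$ is a model of $\Sigma$ over $E$, then $\tau(\Sigma)\subset E^{q(\beta)}$. In particular $E_\Sigma\subset E$.
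\item The group $\Sigma$ has a model over $E_\Sigma$ if $p=0$, and over $E_\Sigma^{1/q}$ for some power $q$ of $p$ if $p>0$.
\item Let $\Delta<\Sigma$ be infinite and commensurated. Then every model of $\Delta$ is a model of $\Sigma$. If $\Delta$ is locally finite, so is $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This follows from~\eqref{eq:character}.

(2) Let $E=E_\Sigma$. The $E$-span $A$ of $\Sigma$ in $\End(V)$ has dimension $d^2$, because the traces against $s_1,\dots,s_{d^2}$ embed it into $E^{d^2}$. So $A$ is an $E$-form of the algebra $\End(V)$. The image of $\bfG$ is the Zariski closure of a subgroup of $A^\times$, hence it is defined over $E$. Let $\bfG'$ be its adjoint quotient. We obtain an isogeny $\theta\colon\bfG\to\bfG'_F$ with $\theta(\Sigma)\subset\bfG'(E)$. If $p=0$ we take $(\bfG',\theta^{-1})$.

If $p>0$, let $\bfH$ be the $E^{1/q}$-group obtained from $\bfG'$ by base change along $x\mapsto x^{1/q}$. The Frobenius isogeny $\bfH_F\to\bfG'_F$ maps $\bfH(E^{1/q})$ onto $\bfG'(E)$. As $\theta$ is purely inseparable, this isogeny factors as $\theta\circ\varphi$ when $q$ is large. Then $(\bfH,\varphi)$ is a model.

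(3) Let $(\bfH,\varphi)$ be a model of $\Delta$ over $E$, let $s\in\Sigma$, and put $h=\varphi^{-1}(s)$. Conjugation by $h$ maps the Zariski dense subgroup $\varphi^{-1}(\Delta\cap s^{-1}\Delta s)$ of $\bfH(E)$ into $\bfH(E)$. So it is defined over $E$, and $h\in\bfH(E)$ because $\bfH$ is adjoint. If $\Delta$ is locally finite, then $p>0$ by the Jordan--Schur theorem, and $E_\Delta\subset\bar\bbF_p$. By (2), $\Delta$ has a model over $\bar\bbF_p$. Hence so does $\Sigma$, and $\Sigma$ is locally finite.
\end{proof}

Let $\bfH$ be a simple group over a global field $K$, and let $\Lambda<\bfH(K)$ be finitely generated and Zariski dense. Call $\Lambda$ \emph{minimal} if for every model of $\Lambda$ over a subfield $E\subset K$ we have $E=K$ and the isogeny is an isomorphism. The commutator map of $\tH$ factors through a $K$-morphism $\bfH\times\bfH\to\tH$. Let $\Lambda'<\tH(K)$ be generated by the image of $\Lambda\times\Lambda$, so that $\iota(\Lambda')\subset\Lambda$.

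\begin{theorem}[Pink {\cite[Theorem~0.2]{Pink2}}]\label{thm:pink-global}
Suppose that $\Lambda$ is minimal, and let $T$ be a set of non-archimedean places at each of which $\Lambda$ is bounded. Then the closure of $\Lambda'$ in $\tH_T$ is open.
\end{theorem}

\begin{prop}\label{prop:minimal}
Suppose that $\Sigma$ is not locally finite and that $E_\Sigma$ is a global field. Then $\Sigma$ has a model $(\bfH,\varphi)$ over a global field $K$, with $K=E_\Sigma$ if $p=0$, that has the following property. Every infinite commensurated subgroup $\Delta<\Sigma$ contains a finitely generated Zariski dense subgroup $\Lambda$ such that $\varphi^{-1}(\Lambda)<\bfH(K)$ is minimal.
\end{prop}

\begin{proof}
Let $K'$ be the global field given by Lemma~\ref{lem:models}(2). For a Zariski dense subgroup $\Lambda<\Sigma$, let $\calM(\Lambda)$ be the set of isomorphism classes of triples $(E,\bfH,\varphi)$, where $E\subset K'$ and $(\bfH,\varphi)$ is a model of $\Lambda$ over $E$.

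We claim that $\calM(\Lambda)$ is finite. As $\tau(\Lambda)$ is infinite, $E_\Lambda$ is a global field. There are finitely many fields between $E_\Lambda$ and $K'$, since a global field has at most one purely inseparable extension of each degree. If $p>0$, then $\tau(\Lambda)$ contains a non-constant element of $K'$. By Lemma~\ref{lem:models}(1) this bounds $q(\beta)$, and leaves finitely many functions $q$. Two models with the same $E$ and $q$ are isomorphic over $F$. The isomorphism matches the two preimages of $\Lambda$, so it is defined over $E$. This proves the claim.

Choose $(K,\bfH,\varphi)\in\calM(\Sigma)$ with $[K':K]\cdot\deg\varphi$ maximal. Let $\Delta$ be given. By Lemma~\ref{lem:models}(3), $\calM(\Delta)=\calM(\Sigma)$ and $\Delta$ is not locally finite. So $\Delta$ has a finitely generated Zariski dense subgroup $\Lambda$. As $\calM(\Lambda)$ is finite, we achieve $\calM(\Lambda)=\calM(\Delta)$ by adding finitely many elements of $\Delta$ to $\Lambda$. Now a model $(\bfH',\psi)$ of $\varphi^{-1}(\Lambda)$ over $E\subset K$ yields $(E,\bfH',\varphi\psi)\in\calM(\Sigma)$. By maximality, $E=K$ and $\deg\psi=1$.
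\end{proof}

\section{Around super-rigidity for lattices in products}\label{sec:superrigidity}

\begin{theorem}\label{thm:BF}
Let $\Gamma<G_1\times\dots\times G_n$ be a lattice with dense projections in a product of locally compact groups. Let $k$ be an algebraically closed field, complete with respect to an absolute value, and let $\bfG$ be a simple $k$-group. If $\rho\colon\Gamma\to\bfG(k)$ has Zariski dense and unbounded image, then $\rho=\bar\rho\circ\pr_i$ for some $i$ and some continuous homomorphism $\bar\rho\colon G_i\to\bfG(k)$.
\end{theorem}

\begin{proof}
For second countable groups $G_i$ this is the theorem of Bader and Furman \cite[Theorem~1.2]{BF}. We reduce to that case by the Kakutani--Kodaira theorem \cite[Theorem~8.7]{HR}: a $\sigma$-compact locally compact group has arbitrarily small compact normal subgroups with second countable quotient.

First let $\Lambda<\Gamma$ be a countable subgroup with Zariski dense and unbounded image. Intersect $\Gamma$ with a product of open $\sigma$-compact subgroups that contains $\Lambda$. Call the intersection $\Gamma'$, and let $L_i$ be the closure of $\pr_i(\Gamma')$. By Lemma~\ref{lem:basic}, $\Gamma'$ is a lattice with dense projections in $\prod L_i$. It embeds as such a lattice into a product of second countable quotients of the $L_i$ by small compact normal subgroups. Hence, for some $i$, the restriction $\rho|_\Lambda$ comes from a continuous homomorphism $L_i\to\bfG(k)$.

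By Lemma~\ref{lem:dense}(2),(3) there is a finitely generated $\Lambda_0<\Gamma$ with Zariski dense and unbounded image. Fix open $\sigma$-compact subgroups $G_i'<G_i$ containing $\pr_i(\Lambda_0)$, and compact normal subgroups $N_i\lhd G_i'$ with $G_i'/N_i$ second countable. Since the group $\bfG(k)$ is complete, it suffices to find $i$ such that $\rho(\gamma)\to1$ as $\pr_i(\gamma)\to1$.

Suppose there is no such $i$. Then for each $i$ there is a sequence $(\gamma_{i,m})_m$ in $\Gamma$ such that $\pr_i(\gamma_{i,m})$ lies in $G_i'$ and tends to $1$ modulo $N_i$, while $\rho(\gamma_{i,m})$ does not tend to $1$. Apply the previous argument to the group $\Lambda$ generated by $\Lambda_0$ and all $\gamma_{i,m}$. We get an index $i$ and a continuous homomorphism $\bar\rho\colon L_i\to\bfG(k)$. The compact group $\bar\rho(L_i\cap N_i)$ is normalized by $\rho(\Lambda_0)$, so it is trivial by Lemma~\ref{lem:dense}(4). The sequence $\pr_i(\gamma_{i,m})$ is relatively compact and all its cluster points lie in $L_i\cap N_i$. Thus $\rho(\gamma_{i,m})\to1$, a contradiction.
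\end{proof}

Archimedean places are controlled by the identity component. We use the structure theory of locally compact groups~\cite{MZ}.

\begin{lemma}\label{lem:arch}
Let $G$ be a locally compact group and $\bfG$ a simple $\bbC$-group. Consider the continuous homomorphisms $\psi\colon G\to\bfG(\bbC)$ with Zariski dense, unbounded image and non-open kernel. Each of them is non-trivial on $G^0$, and they give only finitely many functions $\tau\circ\psi$.
\end{lemma}

\begin{proof}
A continuous homomorphism from a totally disconnected locally compact group to a Lie group has open kernel. So $\psi(G^0)\ne1$. Let $C$ be the maximal compact normal subgroup of $G^0$. It is normal in $G$, and $G^0/C$ is a Lie group; let $\mathfrak l$ be its Lie algebra. By Lemma~\ref{lem:dense}(4), $\psi(C)=1$. So $\psi$ induces a $G$-equivariant homomorphism from $\mathfrak l$ onto a non-zero real subalgebra $\frp$ of the Lie algebra $\frg$ of $\bfG$.

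The complex subspaces $\frp+\sqrt{-1}\,\frp$ and $\frp\cap\sqrt{-1}\,\frp$ are invariant under $\psi(G)$, hence under $\bfG$. So $\frp$ is a real form of $\frg$ or equals $\frg$. In both cases $\frp$ is a simple quotient of $\mathfrak l$, and $\mathfrak l$ has only finitely many of these. The number $\tau(\psi(g))$ is the trace of $g$ on this quotient. It is the real trace in the first case, and in the second case it is the complex trace for one of the two complex structures of the Lie algebra $\frp$.
\end{proof}

\section{An index estimate for commensurated subgroups}\label{sec:index}

Absolute values of non-archimedean local fields are normalized by the scaling of Haar measure. A \emph{local place} $w$ of a field $E$ is an isomorphism class of embeddings of $E$ with dense image into a non-archimedean local field $E_w$. We write $|\cdot|_w$ for the resulting absolute value.

\begin{theorem}[Pink {\cite[Theorem~0.2]{Pink1}}]\label{thm:pink-local}
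For $1\le j\le r$ let $\bfG_j$ be a simple group over a non-archimedean local field $\ell_j$. Let $C<\prod\bfG_j(\ell_j)$ be a compact subgroup whose projection to each factor is Zariski dense. Then there are
\begin{itemize}
\item local fields $k_b$ and simple $k_b$-groups $\bfH_b$, for $b$ in a finite set $B$,
\item a surjection $j\mapsto b(j)$ onto $B$ and continuous embeddings $k_{b(j)}\to\ell_j$,
\item isogenies $\varphi_j\colon(\bfH_{b(j)})_{\ell_j}\to\bfG_j$ with non-zero derivative,
\end{itemize}
such that $C$ lies in the image of the induced map $\varphi\colon\prod_b\bfH_b(k_b)\to\prod_j\bfG_j(\ell_j)$, and the preimage of $C$ in $\prod_b\tH_b(k_b)$ is compact and open.
\end{theorem}

For an element $h$ of a simple group over a local field, let $\lambda(h)\ge1$ be the largest absolute value of an eigenvalue of $\Ad(h)$. The next lemma is the easy half of the formula for the scale function of an algebraic group, cf.~\cite{BW}.

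\begin{lemma}\label{lem:scale}
Let $\bfH_b$ be finitely many simple groups over non-archimedean local fields $k_b$. Let $W<\prod\tH_b(k_b)$ be a compact open subgroup and $h=(h_b)\in\prod\bfH_b(k_b)$. Then
\[
	[W:W\cap h^{-1}Wh]\ge\prod_b\lambda(h_b).
\]
\end{lemma}

\begin{proof}
Some positive power of $h_b$ has a $k_b$-rational semi-simple part $s_b$, which lies in a maximal $k_b$-torus. The roots $\alpha$ with $|\alpha(s_b)|>1$ form a Galois invariant set. Their root groups generate a unipotent $k_b$-subgroup $\bfN_b<\tH_b$, namely the subgroup contracted by $s_b^{-1}$. It is normalized by $h_b$, which commutes with $s_b$. The eigenvalues of $h_b$ on the Lie algebra of $\bfN_b$ are its adjoint eigenvalues of absolute value greater than $1$. So conjugation by $h$ multiplies the Haar measure $\mu$ of $N=\prod\bfN_b(k_b)$ by at least $\prod\lambda(h_b)$. With $W_N=W\cap N$ we get
\[
	[W:W\cap h^{-1}Wh]\ge[W_N:W_N\cap h^{-1}W_Nh]\ge\frac{\mu(W_N)}{\mu(h^{-1}W_Nh)}\ge\prod_b\lambda(h_b).\qedhere
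\]
\end{proof}

In the next proposition $\bfG$ is a split simple group, so that $\bfG$ and $\tau$ are defined over the prime field.

\begin{prop}\label{prop:index}
Let $L$ be a field, $\Lambda<\bfG(L)$ a subgroup, and $\Delta<\Lambda$ a Zariski dense commensurated subgroup. Let $E$ be a subfield of $E_\Lambda$ and let $w_1,\dots,w_r$ be distinct local places of $E$. Suppose that each embedding $E\to E_{w_j}$ extends to an embedding of $L$ into a finite extension $\ell_j$ of $E_{w_j}$, in such a way that $\Delta$ is bounded in $\bfG(\ell_j)$. Then for every $g\in\Lambda$ with $\tau(g)\in E$,
\[
	\prod_{j=1}^r\max\bigl(1,|\tau(g)|_{w_j}\bigr)\le[\Delta:\Delta\cap g^{-1}\Delta g]^6 .
\]
\end{prop}

\begin{proof}
Embed $\Lambda$ diagonally into $\prod\bfG(\ell_j)$. Apply Theorem~\ref{thm:pink-local} to the closure $C$ of $\Delta$, and let $W$ be the preimage of $C$ in $\prod\tH_b(k_b)$. The map $\varphi$ is injective.

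We first show that $\Lambda$ lies in the image of $\varphi$. Let $s\in\Lambda$. For each $j$ the pair $(\bfH_{b(j)},\varphi_j)$ is a model of $\Delta$ over the subfield $k_{b(j)}$ of $\bar\ell_j$. By Lemma~\ref{lem:models}(3) the $j$-th component of $s$ is $\varphi_j(x_j)$ for some $x_j\in\bfH_{b(j)}(k_{b(j)})$. Suppose that $b(j)=b(j')=b$. For $\delta\in\Delta\cap s^{-1}\Delta s$, both $x_j$ and $x_{j'}$ conjugate the $b$-component of $\varphi^{-1}(\delta)$ to the $b$-component of $\varphi^{-1}(s\delta s^{-1})$. These components are Zariski dense in the adjoint group $\bfH_b$, so $x_j=x_{j'}$. Thus $s=\varphi((h_b(s))_b)$ for suitable $h_b(s)\in\bfH_b(k_b)$.

Fix $j$ and put $b=b(j)$. The image of $\tau(s)$ in $\ell_j$ is $(\tau\circ\varphi_j)(h_b(s))$, and it lies in $k_b$ by~\eqref{eq:character}. So the embedding $E_\Lambda\to\ell_j$ takes values in $k_b$, and as a map to $k_b$ it is determined by the function $\tau\circ\varphi_j$ on $\bfH_b$. There are at most two possibilities for this function. As the places $w_j$ are distinct, each $b$ has at most two preimages $j$.

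Put $h_b=h_b(g)$ and $h=(h_b)$. The field $k_b$ is a finite extension of $E_{w_j}$, and the non-zero weights of $V\circ\varphi_j$ have the form $q(\alpha)\alpha$ with $q(\alpha)\le3$. Hence
\[
	\max\bigl(1,|\tau(g)|_{w_j}\bigr)\le\max\bigl(1,|\tau(g)|_{k_b}\bigr)\le\lambda(h_b)^3 .
\]
The product of the left hand sides over all $j$ is therefore at most $\prod_b\lambda(h_b)^6$. Finally, by Lemma~\ref{lem:scale},
\[
	\prod_b\lambda(h_b)\le[W:W\cap h^{-1}Wh]\le[C:C\cap g^{-1}Cg]\le[\Delta:\Delta\cap g^{-1}\Delta g].\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Assume that neither (a) nor (b) holds, and put $\Sigma=\rho(\Gamma)$. We will apply Theorem~\ref{thm:BF} to various representations of $\Gamma$ that have the same kernel as $\rho$. The resulting homomorphism $G_i\to\bfG(k)$ never has open kernel. Otherwise its image would be that of $\Gamma$, by density, and (b) would hold.

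For each $i$ choose an open subgroup $U_i<G_i$ such that $U_i/G_i^0$ is compact. It is commensurated in $G_i$. So
\[
	\Delta_i=\rho\bigl(\Gamma\cap\pr_i^{-1}(U_i)\bigr)
\]
is commensurated in $\Sigma$. Let $I$ be the set of $i$ for which $\Delta_i$ is infinite. For $i\in I$ the group $\Delta_i$ is Zariski dense and not locally finite, by Lemmas~\ref{lem:dense}(1) and~\ref{lem:models}(3).

Suppose that $k$ is non-archimedean and that Theorem~\ref{thm:BF} yields $\bar\rho\colon G_i\to\bfG(k)$. Then $\bar\rho$ is trivial on $G_i^0$, so $\bar\rho(U_i)$ is compact. This group is infinite, since the kernel is not open, and $\Delta_i$ is dense in it. We conclude that
\begin{equation}\label{eq:bounded}
	i\in I\quad\text{and}\quad\Delta_i\text{ is bounded in }\bfG(k).
\end{equation}

\subsection*{Step 1: traces have bounded height}
Let $g\in\Sigma$ and $t=\tau(g)$. Put
\[
	M(g)=\prod_{i\in I}[\Delta_i:\Delta_i\cap g^{-1}\Delta_ig]^6.
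\]
We claim that for every finitely generated field $E$ with $t\in E\subset E_\Sigma$, and for all distinct local places $w_1,\dots,w_r$ of $E$ with $|t|_{w_j}>1$,
\begin{equation}\label{eq:height}
	\prod_{j=1}^r|t|_{w_j}\le M(g).
\end{equation}

By Lemma~\ref{lem:dense}(2) there is a finitely generated $\Lambda<\Sigma$ such that $g\in\Lambda$, $E\subset E_\Lambda$, and $\Lambda\cap\Delta_i$ is Zariski dense for all $i\in I$. Choose a finitely generated field $L\subset F$ with $\Lambda<\bfG(L)$. The uncountable field $E_{w_j}$ has infinite transcendence degree over $E$. Therefore $E\to E_{w_j}$ extends to an embedding of $L$ into a finite extension $\ell_j$ of $E_{w_j}$.

Extend the resulting absolute value from $L$ to $F$, and let $k$ be the completion of $F$. It is algebraically closed. Since $|t|>1$, the group $\Sigma$ is unbounded in $\bfG(k)$. By~\eqref{eq:bounded} there is $i(j)\in I$ such that $\Lambda\cap\Delta_{i(j)}$ is bounded in $\bfG(\ell_j)$. For each $i\in I$, apply Proposition~\ref{prop:index} to $\Lambda\cap\Delta_i<\Lambda$ and to the places $w_j$ with $i(j)=i$. The index occurring there is at most $[\Delta_i:\Delta_i\cap g^{-1}\Delta_ig]$. Multiplying over $i$ gives~\eqref{eq:height}.

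\subsection*{Step 2: the trace field is global}
We first record a consequence of Step~1.
\begin{itemize}
\item[$(*)$] Let $t=\tau(g)$ lie in a global field $E_0\subset E_\Sigma$, and let $u$ be a non-archimedean place of $E_0$ with $|t|_u>1$. Then $[E_\Sigma:E_0]<\infty$.
\end{itemize}
Indeed, suppose that $s\in E_\Sigma$ is transcendental over $E_0$. Sending $s$ to the various transcendental elements of $(E_0)_u$ gives infinitely many distinct local places $w$ of $E_0(s)$, all with $|t|_w=|t|_u$. This contradicts~\eqref{eq:height}. So $E_\Sigma$ is algebraic over $E_0$. For every finite subextension $E$ we have
\[
	|t|_u^{[E:E_0]}=\prod_{w\mid u}|t|_w\le M(g).
\]
This bounds $[E:E_0]$ and proves $(*)$.

Fix a finitely generated Zariski dense subgroup $\Lambda<\Sigma$. Then $\tau(\Lambda)$ is an infinite subset of a finitely generated field. In characteristic $p>0$ it therefore contains an element $t$ that is transcendental over $\bbF_p$. We apply $(*)$ to $E_0=\bbF_p(t)$ and the pole of $t$, and find that $E_\Sigma$ is global.

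Now assume characteristic $0$. If some $t\in\tau(\Sigma)$ were transcendental, the embeddings $\bbQ(t)\to\bbQ_2$ with $|t|=2$ would give infinitely many distinct local places, contradicting~\eqref{eq:height}. So $E_\Sigma$ is algebraic over $\bbQ$, and $\tau(\Lambda)$ is an infinite subset of a number field. If some $t\in\tau(\Lambda)$ is not an algebraic integer, then $(*)$ applies with $E_0=\bbQ(t)$.

Otherwise there are $t\in\tau(\Lambda)$ and an embedding $\bbQ(t)\to\bbC$ with $|t|>d$, since a number field contains only finitely many integers with all conjugates bounded by $d$. By Lemma~\ref{lem:models}(2), $\Sigma$ has a model over $E_\Sigma$. So each extension $e\colon E_\Sigma\to\bbC$ of this embedding gives a Zariski dense representation of $\Gamma$ in $\bfG(\bbC)$ with character $e\circ\tau\circ\rho$. It is unbounded, hence it extends to a continuous homomorphism on $G$ with non-open kernel. Distinct extensions $e$ give distinct characters. By Lemma~\ref{lem:arch} there are only finitely many $e$, so $E_\Sigma$ is again a number field.

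\subsection*{Step 3: the adelic extension}
Let $(K,\bfH,\varphi)$ be the model of Proposition~\ref{prop:minimal} and put $\sigma=\varphi^{-1}\circ\rho$. From now on we regard $\Sigma$ and the $\Delta_i$ as subgroups of $\bfH(K)$. Let $S$ be the set of places at which $\Sigma$ is unbounded. Then $\bfH$ is isotropic at each $\nu\in S$. By Lemma~\ref{lem:dense}(5), $\Sigma$ is relatively compact in $\bfH_{\calV-S}$. As $\bfH(K)$ is discrete in $\bfH_\calV$ and $\Sigma$ is infinite, $S$ is non-empty and $\Sigma$ is discrete in $\bfH_S$.

For $\nu\in S$ apply Theorem~\ref{thm:BF} to $\sigma$, over the completion of an algebraic closure of $K_\nu$. We get an index $i(\nu)$ and a continuous homomorphism $\bar\sigma_\nu$ on $G_{i(\nu)}$. By density it takes values in the closed subgroup $\bfH(K_\nu)$. Put $S_i=\{\nu\in S\mid i(\nu)=i\}$.

If $S_i^\fin$ is non-empty, then by~\eqref{eq:bounded} the group $\Delta_i$ is Zariski dense and bounded at every $\nu\in S_i^\fin$. By Lemma~\ref{lem:dense}(5) it lies in $\bfH(\calO_\nu)$ for almost all such $\nu$, and then so does its closure $\bar\sigma_\nu(U_i)$. Since $G_i=\pr_i(\Gamma)U_i$, the maps $\bar\sigma_\nu$, $\nu\in S_i$, define a continuous homomorphism $\bar\sigma_i\colon G_i\to\bfH_{S_i}$ for each $i$. The product $\bar\sigma\colon G\to\bfH_S$ extends $\sigma$.

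As $\bar\sigma(\Gamma)=\Sigma$ is discrete, Lemma~\ref{lem:proper} applies. So each $\bar\sigma_i$ is open onto a closed subgroup $Q_i$, the group $\Sigma$ is a lattice in $Q=\prod Q_i$, and $\Ker\rho$ is a lattice in $\Ker\bar\sigma$. If only one set $S_i$ were non-empty, then $\Sigma$ would be both dense and discrete in $Q_i$. Then $\bar\sigma_i$ would have open kernel, which is excluded.

\subsection*{Step 4: the archimedean places}
Suppose that $K$ is a number field, and let $\frh$ be the Lie algebra of $\bfH$ over $K$. Let $A\subset\End_K(\frh)$ be the $\bbQ$-span of $\Ad(\Sigma)$. It spans $\End_K(\frh)$ over $K$. So $A$ has no non-zero nilpotent ideal, and its center is a subfield $Z\subset K$. Thus $A$ is central simple over $Z$ and $A\otimes_ZK\cong\End_K(\frh)$. In particular the traces of elements of $A$ lie in $Z$. Since $K=E_\Sigma$, we get $Z=K$ and $A=\End_K(\frh)$. Consequently, every $\Sigma$-invariant real subspace of
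\[
	\frh\otimes_\bbQ\bbR=\bigoplus_{\nu\in\calV^\infty}\frh\otimes_KK_\nu
\]
is a sum of some of these summands.

If $\nu\in\calV^\infty-S$, the closure of $\Sigma$ in $\bfH(K_\nu)$ is an infinite compact group. Its Lie algebra is non-zero and invariant, so it is $\frh\otimes_KK_\nu$. Hence $\bfH(K_\nu)$ is compact. This shows that $(K,\bfH,S)$ is a simple arithmetic datum. (For a function field this was already shown in Step~3.)

The group $\bar\sigma_i(G_i^0)$ is a connected Lie subgroup of $\bfH_{S_i^\infty}$, normalized by $\Sigma$. By Lemma~\ref{lem:arch} it projects non-trivially to each factor. So it is the identity component, and
\begin{equation}\label{eq:arch}
	\bfH^+_{S_i^\infty}\times1<Q_i.
\end{equation}

\subsection*{Step 5: the non-archimedean places}
Suppose that $T=S_i^\fin$ is non-empty, and consider the closed subgroup
\[
	\tilde Q=\{x\in\tH_T\mid(1,\iota(x))\in Q_i\},
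\]
where we write $\bfH_{S_i}=\bfH_{S_i^\infty}\times\bfH_T$. It is normalized by $\Sigma$. By Proposition~\ref{prop:minimal}, $\Delta_i$ contains a minimal subgroup $\Lambda$, and $\Lambda$ is bounded at each place of $T$. For $x\in\Lambda'$ the element $\iota(x)$ lies in $\Sigma\subset Q_i$, and its archimedean component lies in $\bfH^+_{S_i^\infty}$. By~\eqref{eq:arch} we get $\Lambda'\subset\tilde Q$. So $\tilde Q$ is open by Theorem~\ref{thm:pink-global}.

For $\nu\in T$ the open subgroup $\tilde Q\cap\tH(K_\nu)$ of $\tH(K_\nu)$ is normalized by $\Sigma$, which is unbounded at $\nu$. By Lemma~\ref{lem:dense}(4) it is not compact. Hence it equals $\tH(K_\nu)$. These groups generate a dense subgroup of $\tH_T$, so $\tilde Q=\tH_T$. Together with~\eqref{eq:arch} this proves $\bfH_{S_i}^+<Q_i$ for all $i$.

\subsection*{Step 6: arithmeticity}
Since $\Sigma$ is relatively compact in $\bfH_{\calV-S}$, the group $\Sigma_0=\Sigma\cap\bfH(\calO[S])$ has finite index in $\Sigma$. So it is a lattice in $Q$. The group $\Sigma_1=Q\cap\bfH(\calO[S])$ is discrete in $Q$, because $\bfH$ is anisotropic at the archimedean places outside $S$. It contains $\Sigma_0$, necessarily with finite index. By Step~5 it also contains $\bfH(\calO[S])^+$. Hence $\Sigma$ is arithmetically constructed, and (c) holds. \qed

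\section{Proof of Theorem~\ref{thm:linear} and of the corollaries}\label{sec:consequences}

We combine finitely many representations of a lattice $\Gamma<G=\prod G_i$ with dense projections.

\begin{prop}\label{prop:family}
Let $\rho_a\colon\Gamma\to\bfG_a(F_a)$ be finitely many Zariski dense representations in simple groups over algebraically closed fields, none with locally finite image. Then there are an arithmetic datum $(K,\bfH,S)$, a partition $S=S_1\sqcup\dots\sqcup S_n$, discrete groups $\Theta_i$ and continuous homomorphisms $\Phi_i\colon G_i\to\bfH_{S_i}\times\Theta_i$ with the following properties, where $\Phi=\prod\Phi_i$ and $\Theta=\prod\Theta_i$.
\begin{enumerate}
\item The group $\Gamma\cap\Ker\Phi$ equals $\bigcap_a\Ker\rho_a$ and is a lattice in $\Ker\Phi$.
\item Each $\Phi_i$ is open onto a closed subgroup that contains $\bfH^+_{S_i}\times1$ and has trivial amenable radical.
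\item The group $\Phi(\Gamma)$ lies in $\bfH(K)\times\Theta$ and is commensurable with a group between $\bfH(\calO[S])^+\times1$ and $\bfH(\calO[S])\times\Theta$.
\end{enumerate}
If no $\rho_a$ satisfies Theorem~\ref{thm:main}\textup{(b)}, then $\Theta$ is trivial.
\end{prop}

\begin{proof}
Pass to a minimal subfamily with the same common kernel. Each of its members satisfies (b) or (c) of Theorem~\ref{thm:main}. Those satisfying (c) provide simple data $(K_a,\bfH_a,T_a)$ and homomorphisms $\bar\sigma_a\colon G\to(\bfH_a)_{T_a}$. They define $(K,\bfH,S)$, the partition of $S$, and the first components of the $\Phi_i$. Each of the others extends to some $G_i$ with open kernel. We let $\Theta_i$ be the image of $G_i$ under the product of the extensions belonging to $i$. This defines $\Phi$. The group $\Phi(\Gamma)$ lies in a product of discrete groups, so Lemma~\ref{lem:proper} gives (1) and shows that $\Phi$ is open onto a closed subgroup $Q$.

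Let $\rho_a$ satisfy (c), and let $M$ be the intersection of $Q$ with the direct factor $(\bfH_a)_{T_a}$. By minimality of the family there is $\gamma\in\Gamma$ that is killed by all members except $\rho_a$. So $M$ contains a non-trivial element of $\bfH_a(K_a)$, and projects non-trivially to each place of $T_a$. Moreover $M$ is normalized by the projection $\bar\sigma_a(G)$ of $Q$, which contains $(\bfH_a)^+_{T_a}$. By Lemma~\ref{lem:normal} the closed group $M$ contains $(\bfH_a)^+_{T_a}$. Thus $\bfH_S^+\times1<Q$.

Let $N\lhd Q$ be closed and amenable. By Lemma~\ref{lem:normal} it projects trivially to every $\bfH(K_\nu)$. If $\rho_a$ is one of the remaining members, the image of $N$ in $\rho_a(\Gamma)$ is an amenable normal subgroup. Suppose it is non-trivial. By Lemmas~\ref{lem:dense}(1),(2) and~\ref{lem:models}(3) it then contains a finitely generated Zariski dense subgroup, which contradicts the Tits alternative~\cite{Tits}. So $N=1$, and (2) follows.

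A finite index subgroup of $\Phi(\Gamma)$ lies in the discrete group $Q\cap(\bfH(\calO[S])\times\Theta)$. Being a lattice in $Q$, it has finite index there. This gives (3).
\end{proof}

We need one more observation. Let $\pi$ be a homomorphism from $\Gamma$ to a finite product of general linear groups over fields. In each of them take the Zariski closure of the image. A finite index subgroup $\Gamma'<\Gamma$ maps into the identity components. Modulo its radical and then its center, each of these is a product of simple groups, and we get finitely many Zariski dense representations of $\Gamma'$. Discard those with locally finite image and call the others $\rho_a$. Then
\begin{equation}\label{eq:amenable}
	\pi\Bigl(\bigcap_a\Ker\rho_a\Bigr)\text{ is solvable-by-locally finite, hence amenable.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Take $\pi$ faithful. Replace $\Gamma$ by $\Gamma'$, and $G_i$ by the closure of $\pr_i(\Gamma')$, which is open of finite index. Apply Proposition~\ref{prop:family} to the $\rho_a$. By~\eqref{eq:amenable} the group $\Ker\Phi=\prod\Ker\Phi_i$ has an amenable lattice, so it is amenable. Since $\Phi_i(G_i)$ has trivial amenable radical, $\Ker\Phi_i=R_i$. The three assertions now follow from the proposition.
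\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HxD}]
We view $\Gamma$ as a lattice with dense projections in $G=H_1\times\dots\times H_m\times D$. The projection $\rho_a\colon\Gamma\to\bfG_a(\bar k_a)$ has Zariski dense and unbounded image. By Lemma~\ref{lem:dense}(3) this image is not locally finite. Suppose that $\rho_a$ satisfies (b). Then $\rho_a$ is trivial on $\Gamma\cap N$ for some open normal subgroup $N\lhd G$. By Lemmas~\ref{lem:basic} and~\ref{lem:proper}, the projection of $N$ to $H_a$ is compact. But it is open and normal, so it contains $\bfG_a(k_a)^+$, a contradiction.

So Proposition~\ref{prop:family} applies with $\Theta$ trivial. Write $\Ker\Phi=N_1\times\dots\times N_m\times C$. This group contains $\bigcap\Ker\rho_a=\Gamma\cap D$ as a lattice. The closed subgroup $\Gamma\cap D$ is normal in $D$, since it is normalized by a dense subgroup. So the quotient of $\Ker\Phi$ by it is a group of finite Haar measure, hence compact. Thus $C/(\Gamma\cap D)$ is compact, and each $N_a$ is a compact normal subgroup of $H_a$, hence trivial. It follows that $H_a$ is isomorphic to a closed group between $\bfH^+_{S_a}$ and $\bfH_{S_a}$. Any two non-trivial normal subgroups of $H_a$ intersect non-trivially, so $S_a$ consists of a single place $\nu_a$. This proves (1)--(3).

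Both $Q$ and $\Gamma/(\Gamma\cap D)$ are unbounded at every place of $S'$, whereas a compactly generated subgroup of $\bfH_{S'}$ is bounded at almost all places. So if $S$ is infinite, the first group is not compactly generated and the second is not finitely generated. If $S$ is finite, then $\bfH_{S'}^+$ is compactly generated and cocompact in $Q$, and $\Gamma/(\Gamma\cap D)$ is commensurable with $\bfH(\calO[S])$. This group is finitely generated by \cite[Theorem~5.11]{PR} for number fields, and by~\cite{Behr} for function fields, since each simple datum has at least two places.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
Suppose that $\Gamma$ has a non-amenable linear image. By~\eqref{eq:amenable}, a finite index subgroup $\Gamma'$ has a Zariski dense representation in a simple group whose image is not locally finite. The groups $G_i$ have no proper open normal subgroups. Hence $\Gamma'$ has dense projections and case (b) of Theorem~\ref{thm:main} is impossible. In case (c) both $S_1$ and $S_2$ are non-empty. So $\bar\sigma_i$ is non-trivial, hence an isomorphism onto $Q_i$. For $\nu\in S_i$ the group $\bfH(K_\nu)^+$ is closed and normal in $Q_i$, so it equals $Q_i$. In particular $S_i$ is a single place.
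\end{proof}

\appendix

\section{Two examples}

The first example shows that case (a) of Theorem~\ref{thm:main} is needed, even for cocompact lattices that inject into both factors.

\begin{example}\label{ex:locfin}
Let $X=\PGL_2(\bar\bbF_p)$, written as the union of finite subgroups $X_1<X_2<\cdots$. In the group $\prod_mX_m$ consider the closed subgroups
\[
	U_1=\{x\mid x_{2m}=x_{2m+1}\text{ for all }m\},\qquad U_2=\{x\mid x_{2m-1}=x_{2m}\text{ for all }m\}.
\]
Let $G_i$ be the group of sequences that satisfy all but finitely many of the equations defining $U_i$. It is a restricted product of finite groups, with $U_i$ as a compact open subgroup. Let $\Gamma=G_1\cap G_2$ be the group of eventually constant sequences. It is dense in each $G_i$, and we embed it diagonally into $G_1\times G_2$.

The intersection $\Gamma\cap(U_1\times U_2)$ consists of the constant sequences, so it is finite. The coset $(x,y)(U_1\times U_2)$ is determined by the elements $d_{2m+1}=x_{2m+1}x_{2m}^{-1}$ and $d_{2m}=y_{2m}y_{2m-1}^{-1}$, almost all of which are trivial. It contains the element $z\in\Gamma$ given by $z_1=1$ and $z_m=d_mz_{m-1}$. So $\Gamma$ is a cocompact lattice with dense projections.

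Let $\rho\colon\Gamma\to X$ send a sequence to its eventual value. For each $x\in X$, every identity neighbourhood in $G_i$ contains a sequence $(1,\dots,1,x,x,\dots)$. So $\rho$ is onto and does not satisfy (b). It does not satisfy (c) either, as $\bar\bbF_p$ contains no global field.
\end{example}

The second example shows that the direct product decomposition in \cite[Theorem~5.1]{CM} does not survive without finite generation.

\begin{example}\label{ex:nosplit}
Let $\Theta$ be a free group of countably infinite rank, with a surjection $\chi\colon\Theta\to\bbQ^*/(\bbQ^*)^2$. The target embeds into $\bbA_\fin^*/(\bbA_\fin^*)^2$, where $\bbA_\fin$ is the ring of finite adeles of $\bbQ$. Put
\[
	G_2=\{(g,\theta)\in\PGL_2(\bbA_\fin)\times\Theta\mid\det g=\chi(\theta)\text{ modulo squares}\},
\]
and let $\Gamma$ be the subgroup of pairs with $g\in\PGL_2(\bbQ)$. It is linear over $\bbQ$. The kernel $P$ of $G_2\to\Theta$ is open and is the image of $\SL_2(\bbA_\fin)$. The group $\Gamma$ maps onto $\Theta$, and $\Gamma\cap P$ is the image of $\SL_2(\bbQ)$. It follows that $\Gamma$ is a lattice with dense projections in $\PGL_2(\bbR)\times G_2$.

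The centralizer of $P$ in $G_2$ is $\Ker\chi$. Suppose that a finite index subgroup of $G_2$ were the direct product of a group $Q\supset P$, in which $P$ has trivial centralizer, and another group. The second factor would lie in $\Ker\chi$. Then $Q/P$ would be isomorphic to a finite index subgroup of $\bbQ^*/(\bbQ^*)^2$. This is impossible, because $Q/P$ embeds into the torsion-free group $\Theta$.
\end{example}

\end{document}
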